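\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H^3}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\les}{\lesssim}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\far}{\mathrm{far}}
\newcommand{\near}{\mathrm{near}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Soliton resolution on $\R\times\Hp$]{Soliton resolution for energy critical waves on hyperbolic space with a generic potential}
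\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing energy critical wave equation on three-dimensional hyperbolic space with a smooth, rapidly decaying potential, without assumptions of symmetry, sign or size. We prove soliton resolution for generic potentials: there are finitely many steady states, and every finite energy solution is the sum of a steady state, a free wave, and an error that tends to zero in the energy space. For data in any fixed ball of the energy space, this holds for an open dense set of potentials.

The spectral gap of the Laplacian leaves room for localized oscillating solutions of any amplitude. We exclude them by adding to the potential, near the boundary at infinity, an exponentially small term that oscillates along horospheres. This rigidity theorem also implies a Fermi golden rule of some finite order for each internal mode, which leads to convergence in the energy norm.
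\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to describe the long time behavior of real-valued solutions, of arbitrary size, to
\begin{equation}\label{eq}
u_{tt}-\Delta u+Vu=-u^5,\qquad \vec u(0)=(u,u_t)(0)\in\HH:=H^1\times L^2(\Hp).
\end{equation}
Lawrie, Oh and Shahshahani \cite{LOS} proved that all solutions scatter to free waves if $V$ is smooth, compactly supported and repulsive, meaning that $V\ge0$ and $\partial_rV\le0$. They studied \eqref{eq} as a step toward soliton resolution for wave maps on the hyperbolic plane, where potentials arise by linearizing about harmonic maps.

A repulsive potential supports no solitons. A general one can support stable and unstable steady states, and the linearization about each of them can have eigenvalues in the gap $(0,1)$ below the continuous spectrum. We treat this situation.

Let $r$ be the distance to a fixed origin. Our potentials belong to the Fr\'echet space
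\[
\VV:=\{V\in C^\infty(\Hp;\R):\ e^{kr}\nabla^jV\in L^\infty\text{ for all }j,k\},
\]
in which $C_0^\infty$ is dense. We write $F_V(u):=-Vu-u^5$. The set of \emph{steady states}, that is, of real solutions $\phi\in H^1$ of $-\Delta\phi=F_V(\phi)$, is denoted by $\Sigma_V$.

\subsection{Rigidity}
Let $E_+$ and $E_-$ be the retarded and advanced fundamental solutions of $\Box=\partial_t^2-\Delta$. A function $U$ on $\R\times\Hp$ is a \emph{nonradiative solution} if
\begin{equation}\label{nonrad}
U=E_+F_V(U)=E_-F_V(U).
\end{equation}
As we shall see, every limit of time translates $u(t_n+\cdot)$, $t_n\to\infty$, is of this kind. Fix $\gamma:=19/20$, and let $\NN_M(V)$ be the set of \emph{complex-valued} solutions of \eqref{nonrad} with $|U|\le Me^{-\gamma r}$. We call $V$ \emph{rigid} if, for every $M$, all elements of $\NN_M(V)$ are independent of $t$.

\begin{thm}\label{t:rigid}
The rigid potentials form a residual subset of $\VV$.
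\end{thm}

The difficulty is that a wave with time frequency in $[-1,1]$ need not radiate. Hence \eqref{nonrad} does not force $U$ to become stationary near infinity, and unique continuation alone gives nothing.

Our proof uses the absence of symmetry. In the half-space model $\{(y,\theta):y>0,\ \theta\in\R^2\}$, we show that $U$ is analytic in $\theta$ with radius $a-y$ in a strip $y<a$ where $V$ vanishes. We then add to $V$ a term of the form $e^{-\Lambda(a-y)}\cos(\Lambda\theta_1)\varphi(y,\theta)$ with $\Lambda$ large. It scatters the time frequencies $|\Om|>1$ of $U$ into waves of boundary frequency $\Lambda$. These waves are exponentially small, but the rest of the solution is too regular to cancel them. In the limit, $U$ must therefore be band-limited in time throughout the strip. For a polynomial nonlinearity this forces $U$ to be stationary.

\subsection{Asymptotic dynamics}
The main result is the following.

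\begin{thm}[Soliton resolution]\label{t:main}
For each $A>0$ there is an open dense set $\mathcal O_A\subset\VV$ with the following property. If $V\in\mathcal O_A$, then $\Sigma_V$ is finite. Moreover, every solution of \eqref{eq} with $\|\vec u(0)\|_\HH\le A$ is global, and there are $\phi_\pm\in\Sigma_V$ and finite energy solutions $u_L^\pm$ of $\Box u_L=0$ such that
\begin{equation}\label{res}
\|\vec u(t)-(\phi_\pm,0)-\vec u_L^\pm(t)\|_\HH\to0\quad\text{as }t\to\pm\infty .
\end{equation}
In particular, if $V$ belongs to the dense $G_\delta$ set $\bigcap_{A\in\mathbb N}\mathcal O_A$, then \eqref{res} holds for every finite energy solution.
\end{thm}

\begin{rem}
If $-\Delta+V\ge0$, then $\Sigma_V=\{0\}$. For generic potentials, the repulsivity in \cite[Theorem 1.3]{LOS} can thus be replaced by this spectral condition, which allows eigenvalues in the gap. In general, $\phi_\pm$ may be unstable and may have any number of internal modes.
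\end{rem}

\begin{rem}
We do not know whether \eqref{res} fails for some $V\in\VV$, nor whether $\mathcal O_A$ can be chosen independently of $A$. We make no claim about the conjecture for wave maps in \cite{LOSlarge}.
\end{rem}

Theorem \ref{t:rigid} is used twice in the proof. First, it gives convergence to a steady state in $L^3$. This does not yet imply \eqref{res}, because energy could drift away with vanishing speed at the threshold frequency $1$. To exclude this we need a decay rate for the internal modes. If some mode failed to radiate at every order, a power series would produce a complex periodic solution of \eqref{nonrad}. The second application of Theorem \ref{t:rigid} rules this out.

\subsection{Earlier work and origin of the ideas}
The large data theory on $\Hp$ is due to Ionescu, Pausader and Staffilani \cite{IPS} for the Schr\"odinger equation and to \cite{LOS} for the wave equation. We rely on the case $V=0$ of the latter. Gap eigenvalues for geometric wave equations on hyperbolic space are studied in \cite{LOSgap}.

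On $\R^3$, Jia, Liu and Xu \cite{JLX} proved the analogue of Theorem \ref{t:main} for radial solutions, using the channels of energy of Duyckaerts, Kenig and Merle \cite{DKM}. The nonradial problem is discussed in \cite{JLSX}. For the focusing equation on $\R^3$, Chen, Holmer and Shen \cite{CHS} recently classified the compact solutions without symmetry. None of these Euclidean problems has a spectral gap.

In the presence of a gap, Komech and Komech \cite{KK} proved global attraction for a Klein--Gordon field with a point nonlinearity. The principle that a band-limited solution of a polynomial equation is trivial is theirs. Radiation damping of \emph{small} oscillations under a Fermi golden rule goes back to Sigal \cite{Si} and Soffer and Weinstein \cite{SW}; see \cite{BC,LLY} for several modes. For large data, Tao \cite{T1} constructed compact attractors, and the problem of slowly spreading remainders is surveyed in \cite{So}.

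Our perturbation is inspired by the exponential test solutions in the theory of nonscattering potentials \cite{BPS}. We also borrow the double Duhamel argument \cite{T1}, the treatment of the distant past in \cite{Bo,T2}, the use of Wiener's lemma in dispersive estimates \cite{BeG}, and Kato's method for excluding embedded eigenvalues \cite{Ka}.

\subsection{Outline}
Section \ref{s:prelim} collects linear estimates and the Cauchy theory. Part \ref{p:1}, consisting of Sections \ref{s:bdry} and \ref{s:rigid}, proves Theorem \ref{t:rigid}. Part \ref{p:2} treats the dynamics. Section \ref{s:limits} shows that limiting solutions are nonradiative, and Section \ref{s:steady} gives the generic spectral properties of steady states. Section \ref{s:damp} proves radiation damping, and Section \ref{s:main} completes the proof of Theorem \ref{t:main}. Two Carleman estimates are deferred to Section \ref{s:carl}.

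\section{Preliminaries}\label{s:prelim}

Constants depend on $V$ only through finitely many seminorms. We write $d$ for the distance between $x$ and an integration variable $x'$, and set
\[
D=\sqrt{-\Delta},\qquad D_0=\sqrt{-\Delta-1},\qquad D_t=-i\partial_t .
\]
The \emph{spectrum} of a function of $t$ is the support of its Fourier transform, whose variable is $\Om$. The $\FF L^1$ norm of a multiplier $\psi(\Om)$ is the $L^1$ norm of its kernel. We fix an even $\chi\in C_0^\infty(-3,3)$ equal to $1$ on $[-2,2]$.

\subsection{Free waves}
Let $\nu(\Om)=\sqrt{1-\Om^2}$ for $|\Om|\le1$, and $\nu(\Om)=i\operatorname{sgn}(\Om)\sqrt{\Om^2-1}$ otherwise. The operator $E_\pm$ is the time multiplier $R_0(\pm D_t)$, where the resolvent $R_0(\Om)$ has kernel $e^{-\nu d}/(4\pi\sinh d)$. Equivalently, $E_\pm$ is convolution with $1_{\pm t>0}E(|t|)$, where $E(t)=\sin(tD)/D$ has kernel
\begin{equation}\label{kernel}
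\frac{\delta(t-d)}{4\pi\sinh d}-\frac{d}{4\pi\sinh d}\,\frac{J_1(\sqrt{t^2-d^2})}{\sqrt{t^2-d^2}}\,1_{d<t}.
\end{equation}
We call the two terms the \emph{cone part} and the \emph{tail}. The cone part is the kernel of $\sin(tD_0)/D_0$. Since $\ang t\les\ang{\sqrt{t^2-d^2}}\ang d$, the tail is $O(e^{-\gamma d}\ang t^{-3/2})$.

\begin{lem}\label{l:conv}
We have $\int\big(\frac1{\sinh d}+e^{-\gamma d}\big)e^{-5r(x')/4}\,dx'\les e^{-\gamma r(x)}$. Hence $|f|\le e^{-5r/4}$ implies $|E_\pm f|\les e^{-\gamma r}$.
\end{lem}
\begin{proof}
The region $d\le1$ contributes $O(e^{-5r/4})$. If $\vartheta$ is the angle at the origin between $x$ and $x'$, the law of cosines gives $e^d\gtrsim e^{r+r'}\vartheta^2$. As $\vartheta^{-2\gamma}$ is integrable on the sphere, the rest is $\les e^{-\gamma r}\int_0^\infty e^{(2-\gamma-5/4)r'}dr'$.
\end{proof}

Put $S(I)=L^4_t(I;L^{12}_x)$. We use the following estimates from \cite{AP,MT}; see also \cite[Propositions 3.1, 3.2]{LOS}:
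\begin{gather}
\|\vec u\|_{L^\infty_t\HH}+\|u\|_{L^4_tL^{12}_x\cap L^5_tL^{10}_x}\les\|\vec u(0)\|_\HH+\|\Box u\|_{L^1_tL^2_x},\label{str}\\
\|e^{itD}f\|_{L^q}\les|t|^{-3/2}\|D^{2-4/q}f\|_{L^{q'}},\qquad |t|\ge2,\quad 2<q<\infty.\label{disp}
\end{gather}
By \eqref{disp}, $E_\mp$ maps test functions to $L^1_tL^6_x$. So $E_\pm$ is weak-$*$ continuous from $L^\infty_tL^{6/5}_x$ to distributions.

With $I_j=[j,j+1]$ and $1\le p\le\infty$, define
\[
X^p:=\ell^p_jL^\infty_t(I_j;L^3_x),\qquad Y^p:=\ell^p_jL^1_t(I_j;L^{3/2}_x).
\]
Multipliers in $\FF L^1$ are bounded on these spaces.

\begin{lem}\label{l:XY}
The maps $E_\pm:Y^p\to X^p$ and $E_\pm:L^1_tL^2_x\to X^2$ are bounded, and $\|\int e^{-isD}D^{-1}f(s)\,ds\|_{L^2}\les\|f\|_{Y^2}$.
\end{lem}
\begin{proof}
By \eqref{disp} and the embedding $H^{1/2}\subset L^3$,
\begin{equation}\label{disp3}
\|e^{itD}D^{-k}\|_{L^{3/2}\to L^3}\les\ang t^{-3/2},\qquad k=1,2.
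\end{equation}
The first claim is Young's inequality. The last follows from the case $k=2$ by the $TT^*$ argument. Its dual, with Minkowski's inequality, gives the second.
\end{proof}

\begin{lem}\label{l:away}
Let $\chi_1$ be smooth and even, vanish near $[-1,1]$, and equal $1$ outside a compact set. Then
\begin{gather}
|\ang{\chi_1(D)\cos(\tau D)f,g}|\les\ang\tau^{-3}\|f\|_{L^2\cap W^{1,1}}\|g\|_{L^2\cap W^{1,1}},\label{W11}\\
\|e^{-r}\cos(\tau D)e^{-r}\|_{L^2\to L^2}\les\ang\tau^{-3/2}.\label{led}
\end{gather}
\end{lem}
\begin{proof}
Let $\tau\ge1$. Write $\chi_1(D)\cos(\tau D)=\int\cos(sD_0)\,d\mu_\tau(s)$, where $\mu_\tau$ is the inverse Fourier transform of $\chi_1(\ang\lambda)\cos(\tau\ang\lambda)$. The formula for the Klein--Gordon kernel on the line shows that $\mu_\tau$ is a measure of mass $O(\tau^2)$. By nonstationary phase, its mass in $|s|\le c\tau$ is $O(\tau^{-3})$ for some $c>0$. To prove \eqref{W11} it is thus enough to show that $\ang{\cos(sD_0)f,g}$ decays exponentially.

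For $s\ge1$, this quantity equals $\partial_s(J(s)/4\pi\sinh s)$, where
\[
J(s)=\iint\delta(d-s)f(x)g(x')=-\iint_{d>s}\operatorname{div}_x(f\nabla_xd)\,g .
\]
Differentiating in $s$ and using the divergence theorem once more, now in $x'$, we get $|J|+|J'|\les\|f\|_{W^{1,1}}\|g\|_{W^{1,1}}$. This proves \eqref{W11}.

Since the kernel of $\cos(sD_0)$ is supported on $d=|s|$, the operator $e^{-r}\cos(sD_0)e^{-r}$ has norm $O(e^{-|s|/2})$. This gives \eqref{led} for the part $\chi_1(D)\cos(\tau D)$. The remaining part equals $\int\kappa(s)E(\tau-s)\,ds$ with $\kappa$ a Schwartz function. It is controlled by \eqref{disp3}, because $e^{-r}\in L^6$.
\end{proof}

\subsection{Cauchy theory}
A \emph{solution} of \eqref{eq} is real-valued, has $\vec u\in C_t\HH$, and lies locally in time in $L^5_tL^{10}_x$. Local existence and uniqueness follow from \eqref{str}. The conserved energy controls $\|\vec u\|_\HH$, since $\int|V|u^2\le\|V\|_{3/2}\|u\|_6^2$.

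We quote two facts from \cite[Theorem 1.2, Lemma 5.2]{LOS}. For $V=0$, every solution is global, and its $L^5_tL^{10}_x(\R)$ norm is bounded in terms of its energy. Such a bound persists on an interval $I$ if the equation with $V=0$ holds up to an error that is sufficiently small in $L^1_tL^2_x(I)$, depending on the energy.

Treating $Vu$ as an error on short intervals, we conclude that all solutions of \eqref{eq} are global, with
\begin{equation}\label{cauchy}
\sup_t\|\vec u(t)\|_\HH+\sup_{|I|=1}\|u\|_{S(I)\cap L^5_tL^{10}_x(I)}\les1,\qquad
\|F_V(u)\|_{L^1_tL^2_x(I)}\les\|u\|_{S(I)}^4+|I| .
\end{equation}
The constants depend on $\|\vec u(0)\|_\HH$.

Given a point $(t,x)$, let $\tilde u(x')=u(t-d,x')$ be the trace of $u$ on the backward light cone. The energy flux through the cone is $\int\frac12|\nabla\tilde u|^2+\frac12V\tilde u^2+\frac16\tilde u^6$. Therefore
\begin{equation}\label{flux}
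\|\tilde u\|_{L^6(\Hp)}\les1 .
\end{equation}
Likewise, the linear flux identity and Sobolev's inequality give
\begin{equation}\label{flux2}
\|\widetilde{E_+f}\|_{L^6}\les\|f\|_{L^1_tL^2_x}
\end{equation}
when $f$ is supported in a bounded time interval. Pointwise bounds derived from \eqref{kernel} are understood almost everywhere.

\part{Rigidity of nonradiative solutions}\label{p:1}

\section{Analyticity near the boundary at infinity}\label{s:bdry}

\subsection{Regularity}
\begin{lem}\label{l:reg}
If $U\in\NN_M(V)$, then $|\nabla^k_{t,x}U|\le C_{k,M}e^{-9r/10}$ for all $k$. If $V_n\to V$ and $U_n\in\NN_M(V_n)$, then a subsequence converges in $C^\infty_{\rm loc}$ to an element of $\NN_M(V)$.
\end{lem}
\begin{proof}
Let $\alpha_k=\sup_j\|e^{-r}U\|_{H^k_t(I_j;L^2_x)}$, so that $\alpha_0\les1$. Moser's inequality in $t$, at fixed $x$, gives $\sup_j\|e^rF_V(U)\|_{H^k_t(I_j;L^2_x)}\les\alpha_k$. Since $\partial_tE_+$ has kernel $1_{t>0}\cos(tD)$, \eqref{led} yields $\alpha_{k+1}\les\alpha_k$. So all $\alpha_k$ are bounded.

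The operator $\Box$ is elliptic where the time frequency is small compared with the spatial frequency. Interior estimates and Moser's inequality therefore bound the $H^m$ norm of $U$ on a unit space-time ball centered at $(t,x)$ by $C_me^{r(x)}$, for every $m$. Interpolation with $|U|\le Me^{-\gamma r}$, for $m\gg k$, proves the first claim.

The second claim follows from the Arzel\`a--Ascoli theorem and dominated convergence in \eqref{kernel}.
\end{proof}

\subsection{The half-space model}
We use the metric $(dy^2+d\theta^2)/y^2$ with origin $(1,0)$, so that $e^{-r}\simeq y/(1+y^2+|\theta|^2)$. For $U\in\NN_M(V)$ set
\[
w=U/y,\qquad G=F_V(U)/y=-Vw-y^4w^5 .
\]
Let a hat denote the Fourier transform in $\theta$, with dual variable $\xi$. Then
\begin{equation}\label{1d}
\hat w_{tt}-(y\partial_y)^2\hat w+(1+|\xi|^2y^2)\hat w=\hat G .
\end{equation}
For functions of time we use the algebra norm $\|f\|_*:=\sup_{|I|=1}\|f\|_{H^1(I)}$. By Lemma \ref{l:reg}, $\|\hat G(y,\xi)\|_*\les\ang{y\xi}^{-3}y^{7/2}\ang y^{-7}$. With $\mathfrak p(y):=\max(y^{-9/8},y)$, this gives
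\begin{equation}\label{g0}
g_0(\xi):=\sup_{y>0}\mathfrak p(y)\|\hat G(y,\xi)\|_*\les\ang\xi^{-19/8}.
\end{equation}

Write $z=|\xi|y$, $z'=|\xi|y'$, $z_<=\min(z,z')$ and $z_>=\max(z,z')$. The Green's function of \eqref{1d} at frequency $\Om$ is $I_\nu(z_<)K_\nu(z_>)$, in terms of modified Bessel functions. For $\psi\in C_0^\infty(\R)$ we claim that
\begin{equation}\label{bessel}
\|\psi(\Om) I_{\nu(\Om)}(z_<)K_{\nu(\Om)}(z_>)\|_{\FF L^1}\le C_\psi e^{-|z-z'|}(zz')^{-1/20}.
\end{equation}
Indeed, the standard asymptotics give this bound for $|I_\nu K_\nu|$, uniformly for bounded complex $\nu$ with $\Re\nu\ge-1/40$. By Cauchy's estimate it holds for the $\nu$-derivative along $\nu(\Om)$. Now $\nu'(\Om)\in L^{3/2}_{\rm loc}$, and $W^{1,3/2}(\R)\subset\FF L^1$ by the Hausdorff--Young inequality. This proves the claim.

For either sign we now have, with $\nu=\nu(\pm D_t)$,
\begin{equation}\label{rep}
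\psi(D_t)\hat w(y,\xi)=\int_0^\infty\psi(D_t)I_\nu(z_<)K_\nu(z_>)\hat G(y',\xi)\,\frac{dy'}{y'} .
\end{equation}
For sources with compact support in time this follows by taking Laplace transforms. The general case follows by truncation, using Lemma \ref{l:conv} and \eqref{bessel}. We use the right side to define the left side for every $\xi\ne0$.

Suppose that $\psi$ is supported in $\{|\Om|>1\}$, and subtract the two versions of \eqref{rep}. Since $I_{-\nu}-I_\nu=\frac2\pi\sin(\nu\pi)K_\nu$, the difference of the kernels is a multiple of $\sin(\nu\pi)K_\nu(z)K_\nu(z')$. For large $z$, the factor $\sin(\nu\pi)K_\nu(z)$ does not vanish on the support of $\psi$, and it can be absorbed into $\psi$. We obtain the \emph{nonradiation identity}
\begin{equation}\label{ident}
\int_0^\infty\psi(D_t)K_{\nu(D_t)}(|\xi|y)\,\hat G(y,\xi)\,\frac{dy}{y}=0,\qquad \psi\in C_0^\infty(\{|\Om|>1\}),\quad\xi\neq0 .
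\end{equation}

\subsection{Exponentially weighted estimates}
The next lemma is proved in Section \ref{s:carl}.

\begin{lem}\label{l:carl}
Let $0<n\le k$. Let $f(t,y)$ have time spectrum in $\{|\Om|\ge2\}$ and solve
\[
f_{tt}-(y\partial_y)^2f+(1+k^2y^2)f=g .
\]
Assume that the functions $\partial_t^j(y\partial_y)^if$, $i\le2$, are continuous and, uniformly in $t$, are $O(y^2)$ as $y\to0$ and grow at most polynomially as $y\to\infty$. Then, with an absolute constant,
\[
\|f(y)\|_*^2\les\ang{ky}^{-1/2}\int_0^\infty\frac{I_1(ny)^2}{I_1(ny')^2}\|g(y')\|_*^2\,\frac{dy'}{y'} .
\]
\end{lem}

\begin{lem}\label{l:weight}
Put $b(\xi)=|\xi|^{-1/20}+|\xi|^{-1/10}$. For each $y\le1$, almost every $\xi$, and all $0<n\le|\xi|$,
\[
\|\hat w(y,\xi)\|_*\les b(\xi)\,y^{-11/20}\sup_{y'>0}e^{n(y-y')}\mathfrak p(y')\|\hat G(y',\xi)\|_* .
\]
\end{lem}
\begin{proof}
For $\chi(D_t)\hat w$, use \eqref{bessel}, \eqref{rep} and $e^{-|z-z'|}\le e^{n(y-y')}$.

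Next let $\psi(\Om)=\chi(\Om/L)(1-\chi(\Om))$ and $f=\psi(D_t)\hat w$. Subtracting $I_\nu(z)$ times \eqref{ident} from \eqref{rep} gives
\[
f(y)=\int_0^y\psi(D_t)\big(I_\nu(z')K_\nu(z)-I_\nu(z)K_\nu(z')\big)\hat G(y')\,\frac{dy'}{y'} .
\]
For fixed $\xi$ and $L$, this shows that $f$ and its time derivatives are $O(y^3)$ as $y\to0$. They are bounded as $y\to\infty$ by \eqref{rep}. The derivatives in $y$ are then controlled by the equation, so Lemma \ref{l:carl} applies with $k=|\xi|$.

Since $I_1(z)\simeq z\ang z^{-3/2}e^z$, for $y\le1$ we have
\[
I_1(ny)/I_1(ny')\les y^{-1/2}\max\big(1/y',\sqrt{y'}\big)\,e^{n(y-y')}.
\]
Also $\ang{y\xi}^{-1/4}\le|y\xi|^{-1/20}$, and $\psi$ is bounded in $\FF L^1$ uniformly in $L$. The asserted bound therefore holds for $f$, uniformly in $L$. Let $L\to\infty$.
\end{proof}

\begin{prop}\label{p:an}
Let $V\in C_0^\infty$ and $M>0$. There are $a\in(0,1)$, $\delta>0$, $C>0$ and a neighborhood $\mathcal U$ of $0$ in $\VV$, such that $V=0$ on $\{y\le a\}$ and the following holds. Suppose that $W\in\mathcal U$ and that
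\[
\mathfrak w(\xi):=\sup_{y\le a}y^{-2}e^{|\xi|(a-y)}|\hat W(y,\xi)|\quad\text{satisfies}\quad\|\mathfrak w\|_{L^1}\le\delta .
\]
Then for every $U\in\NN_M(V+W)$ there is a function $m$ with
\begin{equation}\label{an}
\|\hat w(y,\xi)\|_*\le y^{-11/20}e^{-|\xi|(a-y)}m(\xi)\quad(y\le a),\qquad\int\ang\xi^{1/20}m\,d\xi\le C .
\end{equation}
\end{prop}
\begin{proof}
Choose $\mathcal U$ so that \eqref{g0} is uniform, and take $a$ so small that $V=0$ on $\{y\le a\}$. The constants below do not depend on $a$. For $N>0$ let $n(\xi)=\min(|\xi|,N)$, which is subadditive. Put
\[
g_N(\xi)=\sup_{y>0}e^{n(\xi)(a-y)}\mathfrak p(y)\|\hat G(y,\xi)\|_*,\qquad X_N=\|bg_N\|_{L^1}.
\]
As $g_N\le e^{n(\xi)}g_0$, the quantity $X_N$ is finite, and $X_N\les1$ for $N\le1$. It is continuous in $N$ by dominated convergence.

Lemma \ref{l:weight} gives $y^{11/20}e^{n(\xi)(a-y)}\|\hat w\|_*\les bg_N$ for $y\le a$. In this region $G=-Ww-y^4w^5$, while for $y\ge a$ the exponential weight is at most one. Since $4-\frac98-5\cdot\frac{11}{20}=\frac18$, we find
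\begin{equation}\label{gN}
g_N\les g_0+\mathfrak w*(bg_N)+a^{1/8}(bg_N)^{*5}.
\end{equation}
For $|\xi|\le1$ we use $g_N\les g_0$ instead, and for $|\xi|\ge1$ we have $b\le2$. Hence
\[
X_N\le C_1(1+\delta X_N+a^{1/8}X_N^5).
\]
If $a$ and $\delta$ are small, continuity gives $X_N\les1$ for all $N$. Then $\|g_N\|_{L^1}\les1$ by \eqref{gN}. By Fatou's lemma, a constant multiple of $b\liminf_Ng_N$ serves as $m$.
\end{proof}

\section{Proof of Theorem \ref{t:rigid}}\label{s:rigid}

\subsection{Band-limited solutions}
\begin{lem}\label{l:band}
Let $U\in\NN_M(V)$. If $U(\cdot,x)$ has spectrum in $[-1,1]$ for all $x$ in a strip $\{y<a\}$, then $U$ is independent of $t$.
\end{lem}
\begin{proof}
Let $\sigma\ge0$ be the least number such that all these spectra lie in $[-\sigma,\sigma]$. In the strip, the function $U^5=-\Box U-VU$ has the same property. By the Paley--Wiener--Bernstein theorem, $U$ is entire in $t$ and
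\[
|U(t+i\tau,x)|^5\le M^5e^{\sigma|\tau|}.
\]
By the converse part of that theorem, $\sigma\le\sigma/5$. So $\sigma=0$, and $Z=U_t$ vanishes for $y<a$. Note that $|\Box Z|\les|Z|$ everywhere.

We use H\"ormander's uniqueness theorem \cite[Theorem 28.3.4]{Ho} in the following form. Suppose that $Z$ vanishes on the side $\{\varphi<\varphi(P)\}$ of a timelike level surface through a point $P$. If $\varphi$ has negative second derivative along every null geodesic tangent to the surface at $P$, then $Z$ vanishes near $P$.

The function $\log y$ satisfies these hypotheses on $\varphi$, because $(\log y)''=-1$ on unit speed geodesics tangent to a horosphere $y=\text{const}$. If $Z\not\equiv0$, minimize
\[
\varphi=\log y+\eps\sqrt{1+t^2+|\theta|^2}
\]
over the support of $Z$. The minimum is attained at a point $P$ with $a\le y\le y_1$, where $y_1$ is independent of $\eps\le1$. In this range the gradient and Hessian of $\varphi-\log y$ are $O(\eps)$. For small $\eps$ the theorem therefore applies at $P$, a contradiction.
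\end{proof}

\subsection{The perturbation}
For $M,q\in\mathbb N$ let
\[
\mathcal K(V)=\Big\{U\in\NN_M(V):\ \sup_{r\le q}|U_t(0,x)|\ge1/q\Big\},\qquad\mathcal B_{M,q}=\{V:\mathcal K(V)\neq\emptyset\}.
\]
By Lemma \ref{l:reg}, $\mathcal K(V)$ is compact and $\mathcal B_{M,q}$ is closed. By time translation invariance, every nonrigid potential lies in some $\mathcal B_{M,q}$. It therefore suffices to show that no $V\in C_0^\infty$ is an interior point of $\mathcal B_{M,q}$. Suppose that $V$ is one, and take $a,\delta,\mathcal U$ from Proposition \ref{p:an}.

\emph{Step 1: Finitely many test functions.} Consider the functionals
\[
\ell(U)=\iint y^{-1/2}\varphi(y,\theta)\,(\psi(D_t)w)(0,y,\theta)\,d\theta\,\frac{dy}y .
\]
Here $\psi\in C_0^\infty(\{|\Om|>1\})$, and $\varphi=\alpha(y)\beta(\theta)$ is real, with $\alpha\in C_0^\infty(0,a)$ and $\hat\beta\in C_0^\infty(\R^2)$. These functionals are continuous on $\mathcal K(V)$. By Lemma \ref{l:band}, they have no common zero there. By compactness, finitely many of them, $\ell_1,\dots,\ell_L$, already have no common zero. Let $(\psi_k,\varphi_k)$ be the data of $\ell_k$, and set
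\[
W_\Lambda=\sum_{k=1}^Le^{-k\Lambda(a-y)}\cos(k\Lambda\theta_1)\,\varphi_k(y,\theta).
\]
Each $\varphi_k$ is supported away from $y=a$, so $W_\Lambda\to0$ in $\VV$ as $\Lambda\to\infty$. The corresponding norm $\|\mathfrak w\|_{L^1}$ is bounded uniformly in $\Lambda$. After multiplying the $\varphi_k$ by a small constant, it is at most $\delta$.

For large $\Lambda$ there is thus some $U_\Lambda\in\mathcal K(V+W_\Lambda)$, and it satisfies \eqref{an} with a function $m_\Lambda$. Along a sequence, $U_\Lambda\to U\in\mathcal K(V)$. We will show that $\ell_k(U)=0$ for every $k$, which is a contradiction.

\emph{Step 2: The identity at frequency $k\Lambda$.} Fix $k$ and put
\[
\psi^z(\Om)=(2z/\pi)^{1/2}e^zK_{\nu(\Om)}(z)\,\psi_k(\Om).
\]
By the asymptotics of $K_\nu$, these multipliers are bounded in $\FF L^1$ for $z>0$, and they converge to $\psi_k$ in $\FF L^1$ as $z\to\infty$. Multiplying \eqref{ident} by $(2|\xi|/\pi)^{1/2}e^{a|\xi|}$, we get
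\begin{equation}\label{ident2}
\int_0^\infty y^{-1/2}e^{|\xi|(a-y)}\big(\psi^{|\xi|y}(D_t)\hat G_\Lambda\big)(0,y,\xi)\,\frac{dy}y=0 .
\end{equation}
Let $\xi=(k\Lambda,0)+\xi'$. We take the limit of \eqref{ident2} in $L^1(\{|\xi'|\le1\})$. There are three negligible contributions.

\begin{itemize}
\item The region $y\ge a$ contributes $O(g_0(\xi))$, which tends to zero.
\item For $y\le a$, the term $y^4w_\Lambda^5$ contributes $O(m_\Lambda^{*5}(\xi))$. By \eqref{an}, this is $O(\Lambda^{-1/20})$ in $L^1$.
\item Expand the cosines in $W_\Lambda$ into exponentials $e^{il\Lambda\theta_1}$, $0<|l|\le L$. By \eqref{an}, the $l$-th term of $W_\Lambda w_\Lambda$ contributes $O\big((h*m_\Lambda)(\xi-(l\Lambda,0))\big)$, with a fixed bounded function $h$ of compact support. For $l\ne k$, this is again $O(\Lambda^{-1/20})$ in $L^1$.
\end{itemize}

The only remaining term is
\[
-\frac12\int_0^ay^{-1/2}e^{(|\xi|-k\Lambda)(a-y)}\big(\psi^{|\xi|y}(D_t)\widehat{\varphi_kw_\Lambda}\big)(0,y,\xi')\,\frac{dy}y .
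\]
Since $|\xi|-k\Lambda\to\xi_1'$, it converges, uniformly for $|\xi'|\le1$, to
\[
-\frac12\int_0^ay^{-1/2}e^{\xi_1'(a-y)}\big(\psi_k(D_t)\widehat{\varphi_kw}\big)(0,y,\xi')\,\frac{dy}y .
\]
This continuous function of $\xi'$ must vanish. At $\xi'=0$ we obtain $\ell_k(U)=0$, which proves Theorem \ref{t:rigid}. \qed

\part{Asymptotic dynamics}\label{p:2}

\section{Limits of time translates}\label{s:limits}

In this section $V\in\VV$ is arbitrary, and $u$ is a solution with $\sup_t\|\vec u(t)\|_\HH\le A$. Constants may depend on $A$. Let $\LL_A(V)$ be the set of such solutions that also satisfy \eqref{nonrad}.

\subsection{Absence of concentration}
Write $F=F_V(u)$, and let $u^0$ be the free wave with data $\vec u(0)$. Let $I^-$ and $I$ be adjacent intervals in $(0,\infty)$ of length at most one, with $I^-$ on the left. On $I$ we split
\begin{equation}\label{split}
u=u^0+u^{\far}+u^{\near},\qquad u^{\far}=E_+(1_{[0,\inf I^-]}F),\quad u^{\near}=E_+(1_{I^-\cup I}F).
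\end{equation}
Set $\sigma(\tau)=\limsup_{t\to\infty}\|u\|_{S([t,t+\tau])}$.

When $u\in\LL_A(V)$, we instead start at time $-\infty$, take $u^0=0$, allow all intervals, and define $\sigma$ with a supremum over $t\in\R$. The next lemma covers both cases.

\begin{lem}\label{l:conc}
We have $|u^{\far}|\les|I^-|^{-1/2}$ on $I$, and $\sigma(\tau)\les\tau^{1/8}$ for $\tau\le1$.
\end{lem}
\begin{proof}
By \eqref{cauchy} and \eqref{flux}, $F$ is bounded in $L^{6/5}$ on time slices and on cones. The cone part of $u^\far$ involves only $d\ge|I^-|$, where $1/\sinh d$ has $L^6$ norm $O(|I^-|^{-1/2})$. The tail contributes $O(1)$. This proves the first claim.

On $I$, the function $u^\far$ is a free wave of bounded energy. So it is bounded in $L^6$, and by interpolation it is $O(|I^-|^{-1/4})$ in $L^{12}$. With \eqref{str} and \eqref{cauchy} we get
\begin{equation}\label{step}
\|u\|_{S(I)}\le\|u^0\|_{S(I)}+C\big((|I|/|I^-|)^{1/4}+\|u\|^4_{S(I^-\cup I)}+|I^-\cup I|\big).
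\end{equation}

Fix a small $\eps$. Divide $[0,\infty)$ into consecutive intervals $J_k$, each maximal subject to $\|u\|_{S(J_k)}\le\eps$ and $|J_k|\le\eps^4$. For large $k$ we have $\|u^0\|_{S(J_k)}\le\eps/4$, and then \eqref{step} gives $|J_k|\ge c\eps^4|J_{k-1}|$. By \eqref{cauchy}, a unit interval meets at most $N=N(\eps)$ of the $J_k$. So among any $N+1$ consecutive ones, some interval has length at least $1/(N+1)$. It follows that $|J_k|\ge c(\eps)>0$ for all large $k$. For $u\in\LL_A(V)$ we can start the partition at an arbitrarily early time. In both cases, $\sigma(\tau)\to0$ as $\tau\to0$, at a rate that is uniform in $u$.

For $s,\tau_0\le1$, \eqref{step} gives
\[
\sigma(s^3\tau_0)\le C\big(s^{1/2}+\sigma(s\tau_0)^4\big).
\]
Choose $s_0$ with $2Cs_0^{1/8}\le1$, and then $\tau_0$ with $\sigma(\tau_0)\le s_0^{3/8}$. The bound $\sigma(s\tau_0)\le s^{1/8}$ holds on $[s_0^3,s_0]$ and passes from $s$ to $s^3$. Hence it holds for all $s\le s_0$.
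\end{proof}

\begin{lem}\label{l:LtoS}
Let $\phi$ be a bounded function of $x$, and suppose that $\limsup_{t\to\infty}\|u(t)-\phi\|_{L^3}\le\delta\le1$. Then $\limsup_{t\to\infty}\|u-\phi\|_{S([t,t+1])}\les\delta^{1/10}$.
\end{lem}
\begin{proof}
Use \eqref{split} with $|I|=|I^-|=\tau$. Where $|u-\phi|\ge C\tau^{-1/2}$, we have $|u-\phi|\le2|u^0|+2|u^\near|$. By Lemma \ref{l:conc}, $\|u^\near\|_{S(I)}\les\tau^{1/2}$ at late times. Summing fourth powers over $O(1/\tau)$ intervals, this region contributes $O(\tau^{1/4})$. The complement contributes $O(\tau^{-3/8}\delta^{1/4})$ by H\"older's inequality. Take $\tau=\delta^{2/5}$.
\end{proof}

\subsection{Compactness and decay}
\begin{lem}\label{l:lim}
Suppose either that $U_n\in\LL_A(V_n)$ with $V_n\to V$, or that $U_n=u(t_n+\cdot)$ with $t_n\to\infty$.
\begin{enumerate}
\item If $r(x_n)\to\infty$, then $\|U_n(0)\|_{L^2(B(x_n,1))}\to0$.
\item Along a subsequence, $U_n(0)\to U(0)$ in $L^3$ for some $U\in\LL_A(V)$.
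\end{enumerate}
\end{lem}
\begin{proof}
For $t\ge0$ we have
\[
u=u^0+E_+(1_{t>0}F)=u^++E_-F .
\]
Here $u^+$ is a weak limit, as $T\to\infty$, of the free waves that agree with $\vec u$ at time $T$. By \eqref{str}, $u^0$ and $u^+$ tend to zero in $S([t,t+1])$ as $t\to\infty$.

Let $h_n$ be either the identity, or isometries taking the origin to $x_n$. By \eqref{cauchy} and Rellich's theorem, a subsequence of $U_n(t,h_nx)$ converges in $C_{\rm loc}(\R;L^2_{\rm loc})$. The nonlinearities converge weak-$*$ in $L^\infty_tL^{6/5}_x$. So the limit $U$ satisfies \eqref{nonrad}, with potential $V$ in the first case and $0$ in the second. It inherits the bounds \eqref{cauchy}, and is therefore a solution.

In the second case, $U\in L^5_tL^{10}_x(\R)$ by \cite{LOS}. By \eqref{nonrad} and \eqref{str}, its norm $N(T)$ on $(-\infty,T)$ satisfies $N(T)\les N(T)^5$. Thus $U$ vanishes at early times, and so $U=0$. This proves (1).

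In the first case, (1) shows that $f_n=U_n(0)-U(0)$ tends to zero in $L^2(B(x,1))$ uniformly in $x$. By interpolation the same holds in $L^3(B(x,1))$. Now (2) follows from $\|f\|_3^3\les\|f\|_{H^1}^2\sup_x\|f\|_{L^3(B(x,1))}$.
\end{proof}

\begin{prop}\label{p:decay}
Every $U\in\LL_A(V)$ belongs to $\NN_M(V)$ for some $M$.
\end{prop}
\begin{proof}
\emph{Step 1: Boundedness.} Fix the tip $(t,x)$ of a cone and $\rho\le1$. Use \eqref{split} with $I=[t-\tau,t]$ and $|I^-|=\tau=\rho^{1/2}$. Lemma \ref{l:conc} and \eqref{flux2} give
\[
\|\tilde U\|_{L^6(d<\rho)}\les\tau^{-1/2}\rho^{1/2}+\tau^{1/2}\les\rho^{1/4}.
\]
Summing over dyadic $\rho$, we find $\int_{d<1}|\tilde U|^5d^{-1}\les\sum\rho^{5/4}\rho^{-1/2}\les1$. The other contributions to $E_+F_V(U)$ are bounded as in Lemma \ref{l:conc}. So $U\in L^\infty$.

\emph{Step 2: Decay.} Let $\eps(t,x)$ be the integral of $e^{d/4}U^4$ against the absolute value of the kernel of $E_+$. We claim that $\eps\to0$ as $r(x)\to\infty$, uniformly in $t$.

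The function $U^4$ is bounded in $L^{3/2}$ on slices and cones, while $e^{d/4}e^{-\gamma d}\in L^3$. So the contribution of $d>R$ tends to zero as $R\to\infty$, uniformly in $(t,x)$.

Now fix $R$. By Lemma \ref{l:lim}(1), $\sup_t\|U(t)\|_{L^2(B(x,R))}\to0$ as $r(x)\to\infty$. Since $U$ is bounded, this handles the tail. For the cone part, use $d^{-1}\in L^2_{\rm loc}$ and the trace inequality
\[
\int_{d<R}\tilde U^8\les\int_{t-R-1}^{t}\int_{B(x,R)}\big(U^8+|U|^7|U_t|\big)\to0 .
\]
This proves the claim.

Let $\mu=e^{\min(r,N)/4}$, so that $\mu(x)\le e^{d/4}\mu(x')$. From $U=E_+F_V(U)$ and Lemma \ref{l:conv} we get
\[
\mu|U|\le C+\eps\|\mu U\|_\infty .
\]
Outside a fixed ball we have $\eps\le\frac12$, and inside it $\mu|U|\les1$. So $\|\mu U\|_\infty\les1$ uniformly in $N$, that is, $|U|\les e^{-r/4}$. Then $|F_V(U)|\les e^{-5r/4}$, and Lemma \ref{l:conv} finishes the proof.
\end{proof}

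\section{Steady states of generic potentials}\label{s:steady}

Let $\phi\in\Sigma_V$. The equation gives $\|\phi\|_{H^1}\les1$ and $|\phi|^4\le\|V\|_\infty$. Kato's inequality gives $|\phi|\le R_0(0)|V\phi|\les e^{-2r}$. It follows that $\Sigma_V$ is compact in $H^1$ and depends upper semicontinuously on $V$. Set
\[
Q=V+5\phi^4=O(e^{-8r}),\qquad H=-\Delta+Q,\qquad\TT(\Om)=I+R_0(\Om)Q .
\]
By \eqref{disp3}, the function $k(t)=1_{t>0}E(t)Q$ takes values in the compact operators on $L^3$ and is integrable in norm. It is norm continuous for $t>0$, since $Q:L^3\to L^2$. We have $\TT=I+\hat k$.

Let $B=e^{-\gamma r}L^\infty$ and $B'=e^{-4r}L^\infty$. By the explicit kernel, the maps $R_0(\Om):B'\to B$ and $R_0(\Om)Q:L^3\to B$ are uniformly bounded, and they are smooth in $\Om\ne\pm1$.

A null vector $\ee\in L^3$ of $\TT(\Om)$ solves $H\ee=\Om^2\ee$. For $|\Om|<1$, the null vectors are exactly the eigenfunctions. Since $\ee=-R_0Q\ee$ and $Q\ee=O(e^{-8r})$, dominated convergence shows that $f=\ee\sinh r$ satisfies
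\begin{equation}\label{tail}
e^{\nu r}f\to\mathfrak a,\qquad e^{\nu r}\partial_rf\to-\nu\mathfrak a\qquad(r\to\infty),
\end{equation}
uniformly on the sphere, for some continuous function $\mathfrak a$. The next lemma is proved in Section \ref{s:carl}.

\begin{lem}\label{l:uc}
If $\mathfrak a\equiv0$, then $\ee=0$.
\end{lem}

For $|\Om|>1$, Green's identity $\operatorname{Im}\int_{\mathbb S^2}\bar f\partial_rf=0$ forces $\mathfrak a\equiv0$. Hence $\TT(\Om)$ is invertible for $|\Om|>1$.

\begin{defn}
The potential $V$ is \emph{nonresonant} if the following holds for every $\phi\in\Sigma_V$. The operators $\TT(0)$ and $\TT(1)=\TT(-1)$ are invertible. The eigenvalues $\om_1^2<\dots<\om_J^2$ of $H$ in $(0,1)$ are simple. The numbers $1,\om_1,\dots,\om_J$, where $\om_j>0$, are linearly independent over $\mathbb Q$.
\end{defn}

The invertibility of $\TT(0)$ and $\TT(1)$ implies that the total multiplicity of the eigenvalues in $(0,1)$ is finite, and that it is stable under small changes of $Q$.

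\begin{prop}\label{p:nonres}
The nonresonant potentials form a residual subset of $\VV$.
\end{prop}
\begin{proof}
\emph{Step 1: Nondegeneracy.} Let $\mathcal O$ be the set of $V$ for which $H$ is invertible at every steady state. By compactness and the implicit function theorem, $\mathcal O$ is open. Near each of its points, $\Sigma_V$ consists of finitely many smooth branches.

We show that $\mathcal O$ is dense. By adding a small positive potential, we may assume that $-\Delta+V$ is invertible. Then $\Sigma_V\setminus\{0\}$ is compact. If $\phi\neq0$ and $0\ne\ee\in\ker H$, then $\phi\ee\not\equiv0$ by elliptic unique continuation. So there are $W_1,\dots,W_m\in C_0^\infty$ such that the map
\[
H^1\times\R^m\ni(\phi,s)\mapsto-\Delta\phi+\Big(V+\sum s_iW_i\Big)\phi+\phi^5\in H^{-1}
\]
is a submersion at all of its zeros with $s$ small. Sard's theorem, applied to the projection of the zero set onto $s$, gives $V+\sum s_iW_i\in\mathcal O$ for almost all small $s$.

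\emph{Step 2: Variation of $Q$.} Since $\VV$ is separable, it now suffices to work locally in $\mathcal O$, on one branch. The derivative of $Q$ in the direction $W\in C_0^\infty$ is $\dot Q=W-20\phi^3H^{-1}(\phi W)$. Hence, for bounded $\varrho$,
\begin{equation}\label{var}
\int\dot Q\varrho=0\ \text{ for all }W\quad\Longrightarrow\quad\varrho=20\phi H^{-1}(\phi^3\varrho)=O(e^{-4r}).
\end{equation}
By \eqref{tail} and Lemma \ref{l:uc}, the square of a nonzero null vector of $\TT(\Om)$, $0<\Om\le1$, is never $O(e^{-4r})$. We use this three times. Each of the conditions below is open, so we only prove density.

\emph{Step 3: The threshold.} In a given open set, choose $V$ minimizing $\dim\ker\TT(1)$. This dimension is then locally constant, so null vectors can be continued smoothly. Differentiate $\ee+R_0(1)Q\ee=0$, multiply by $Q\ee$ and integrate. This gives $\int\dot Q\ee^2=0$ for all $W$. By \eqref{var}, the kernel is trivial.

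\emph{Step 4: Simplicity.} In a small open set on which $\TT(1)$ is invertible, choose $V$ maximizing the number of distinct eigenvalues in $(0,1)$. Then no eigenvalue splits under perturbation, so $\dot Q$ acts as a scalar on each eigenspace. If $\ee,\ee'$ were real, orthonormal, and in the same eigenspace, we would have $\int\dot Q(\ee+i\ee')^2=0$ for all $W$. This contradicts \eqref{var}.

\emph{Step 5: Independence.} Let $0\neq m\in\mathbb Z^J$, and let $\ee_j$ be the real normalized eigenfunctions. If $m\cdot\om$ is constant on an open set, then \eqref{var} gives $\sum m_j\om_j^{-1}\ee_j^2=O(e^{-4r})$. Take the largest $j$ with $m_j\neq0$. By \eqref{tail}, the other terms decay faster than $e^{-2(1+\nu(\om_j))r}$. So $\mathfrak a\equiv0$ for $\ee_j$, contradicting Lemma \ref{l:uc}. Each of the countably many relations $m\cdot\om=m_0\in\mathbb Z$ therefore holds only on a nowhere dense set.
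\end{proof}

\section{Radiation damping of internal modes}\label{s:damp}

Let $V$ be rigid and nonresonant, and let $\phi\in\Sigma_V$. If $u$ is a solution, then $w=u-\phi$ satisfies
\[
w_{tt}+Hw=-N(w),\qquad N(w)=10\phi^3w^2+10\phi^2w^3+5\phi w^4+w^5 .
\]
Given a sequence $v_1,v_2,\dots$, let $N_k[v]$ be the coefficient of $s^k$ in $N(\sum s^lv_l)$. It depends only on $v_1,\dots,v_{k-1}$, and $N_1=0$. For $\Om\ne\pm\om_j$ put
\[
R_H(\Om)=\TT^{-1}R_0=R_0-R_0Q\TT^{-1}R_0 .
\]
As a map from $B'$ to $B$, this is smooth away from $\pm1$ and $\pm\om_j$. It is uniformly bounded away from $\pm\om_j$, because $\hat k\to0$ at infinity.

\subsection{The Fermi golden rule}
Fix $j$. Define $\psi_1=\ee_j$ and $\psi_n=-R_H(n\om_j)N_n[\psi]$ for $n\ge2$, and set
\[
\Gamma_{j,n}=\big(R_0(n\om_j)-R_0(-n\om_j)\big)\big(Q\psi_n+N_n[\psi]\big).
\]

\begin{lem}\label{l:fgr}
For each $j$ there is $n_j\ge2$ with $\Gamma_{j,n_j}\ne0$.
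\end{lem}
\begin{proof}
The operators $R_H(n\om_j):B'\to B$, $n\ge2$, are uniformly bounded. The map $N$ is a polynomial from $B$ to $B'$ vanishing to second order. For small $s>0$, the contraction principle in $\ell^1(\mathbb N;B)$ therefore solves the recursion with first term $s\ee_j$. This shows that $\sum s^n\|\psi_n\|_B<\infty$. Put
\[
U=\phi+\sum_{n\ge1}s^n\psi_ne^{in\om_jt}.
\]
Since $\psi_n=-R_0(n\om_j)(Q\psi_n+N_n[\psi])$, we have $U=E_+F_V(U)$. Note that $\Gamma_{j,1}=0$. If all other $\Gamma_{j,n}$ vanished as well, then also $U=E_-F_V(U)$. Thus $U$ would be a nonstationary element of some $\NN_M(V)$, contradicting rigidity.
\end{proof}

\subsection{Decay of the internal modes}
\begin{prop}\label{p:damp}
Given $A$, there are $\eps_0>0$ and a neighborhood of $V$ with the following property. Let $V'$ lie in this neighborhood, and let $\phi'\in\Sigma_{V'}$ be the continuation of $\phi$. Let $u$ solve \eqref{eq} with potential $V'$, and assume that
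\[
\sup_t\|\vec u(t)\|_\HH\le A,\qquad\limsup_{t\to\infty}\|u(t)-\phi'\|_{L^3}\le\eps_0 .
\]
Then $\|u(t)-\phi'\|_{L^3}\to0$. Moreover, there is $\psi\in C_0^\infty(\R)$, equal to $1$ near $\Om=1$, such that
\begin{equation}\label{thr}
\psi(D_t)\FF\in Y^2,\qquad\text{where }\FF:=1_{t>0}\big(F_{V'}(\phi')-F_{V'}(u)\big).
\end{equation}
\end{prop}
\begin{proof}
We give the proof for $V'=V$, and address uniformity at the end. Let $K=1+\max_j n_j$, with $K=1$ if $J=0$. Take $\eta>0$ so small that
\begin{equation}\label{eta}
|m\cdot\om+m_0|>10K\eta\quad\text{for all integer }(m,m_0)\neq0\text{ with }\textstyle\sum|m_j|\le2K,\ |m_0|\le1 .
\end{equation}
Constants that depend on $\eta$ are written $C_\eta$.

\emph{Step 1: Truncation in time.} Let $\vartheta(t)$ be a standard cutoff, equal to $1$ on $[T_0,T]$ and supported in $[T_0-1,T+1]$. Then $v=\vartheta w$ solves
\[
v_{tt}+Hv=f:=g-N(v),\qquad\|g\|_{L^1_tL^2_x}\les1,
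\]
by \eqref{cauchy}. Put $\chi_\eta(\Om)=\chi(3\Om/\eta)$, and define the Schwartz functions
\[
z_j=\chi_\eta(D_t-\om_j)\ang{v,\ee_j},\qquad \|z\|_p:=\sum_j\|z_j\|_{L^p},\qquad v_1:=\sum_j(z_j+\bar z_j)\ee_j .
\]
Let $\eps=\|z\|_\infty+\sup_{|I|=1}\|v\|_{S(I)}$. By Lemma \ref{l:LtoS} and the boundedness of $w$ in $L^2$, we can make $\eps$ as small as we like, uniformly in $T$, by taking $\eps_0$ small and $T_0$ large.

\emph{Step 2: A Green's operator.} We use the operator-valued Wiener lemma \cite{BP,Pr}: if $k$ is an integrable operator-valued function and $I+\hat k(\Om)$ is invertible for all real $\Om$, then the inverse is $I+\hat k_1(\Om)$ with $k_1$ integrable.

Our $\TT$ is holomorphic near $(-1,1)$, and on the real axis it fails to be invertible only at $\pm\om_j$. Deform its argument smoothly into the complex plane within distance $\eta/2$ of these points. This changes $\TT$ by a smooth function of compact support and makes it invertible everywhere. Let $k_1$ be the kernel provided by Wiener's lemma.

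Put $\Pi=\sum_{j,\pm}\chi_\eta(D_t\mp\om_j)$, and let $P_j^\perp$ be the projection off $\ee_j$. Define
\[
\GG f=(1-\Pi)(I+k_1*)E_+f+\sum_{j,\pm}\chi_\eta(D_t\mp\om_j)(H-D_t^2)^{-1}P_j^\perp f .
\]
Since $v+k*v=E_+f$, we have
\begin{equation}\label{vG}
v=v_1+\GG(g-N(v)).
\end{equation}
The symbols in the last sum are smooth and compactly supported, with values in the bounded operators from $H^{-1}$ to $H^1$. So by Lemma \ref{l:XY}, $\GG$ maps $Y^p\to X^p$ and $L^1_tL^2_x\to X^2$, with norm at most $C_\eta$. It does not enlarge the spectrum, and it equals $R_H(D_t)$ away from the support of $\Pi$.

For inputs $f$ with spectrum in a fixed bounded set, we also have
\begin{equation}\label{Gband}
\|\GG f\|_{L^p_t(L^3\cap L^\infty)}\le C_\eta\|f\|_{L^p_t(L^{3/2}\cap L^2)}.
\end{equation}
Indeed, $(\partial_t^2+H)\GG f$ equals $f$ minus the terms $\chi_\eta(D_t\mp\om_j)\ang{f,\ee_j}\ee_j$. Bernstein's inequality controls $\partial_t^2\GG f$ in $L^p_tL^3_x$. Local elliptic regularity then gives the bound in $L^\infty_x$.

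\emph{Step 3: Expansion.} Define $v_k=-\GG N_k[v]$ for $2\le k<K$, and $v^b=\sum_{k<K}v_k$. Then $v_k$ and $N_k[v]$ are finite sums of $k$-linear expressions in the $z_j$ and $\bar z_j$. We call these \emph{monomials} of degree $k$. A monomial with $a_j$ factors $z_j$ and $b_j$ factors $\bar z_j$ has spectrum within $k\eta$ of its \emph{frequency} $\sum(a_j-b_j)\om_j$.

By \eqref{Gband} and induction, H\"older's inequality holds for monomials. That is, if $1/p=\sum1/p_i\le1$, a monomial of $v_k$ is bounded in $L^p_t(L^3\cap L^\infty)$ by $C_\eta$ times the product of the $L^{p_i}$ norms of its factors. The same bound holds in $Y^p$ for the monomials of $Qv_k+N_k[v]$.

The difference $N(v^b)-\sum_{k<K}N_k[v]$ consists of monomials of degree at least $K$. So its $Y^2$ norm is at most $C_\eta\|z\|_{2K}^K$. Also,
\[
|N(v)-N(v^b)|\les(|v|+|v^b|)(|\phi|+|v|+|v^b|)^3\,|v-v^b| .
\]
The coefficient of $|v-v^b|$ is at most $C_\eta\eps$ in $L^1_tL^3_x$ on each unit interval. Hence \eqref{vG} gives
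\[
\|v-v^b\|_{X^2}\le C_\eta\big(1+\|z\|_{2K}^K+\eps\|v-v^b\|_{X^2}\big).
\]
All of these norms are finite, because $v$ has compact support in time. Put $\FF_T=Qv+N(v)$. For small $\eps$ we conclude that
\begin{equation}\label{rem}
\|v-v^b\|_{X^2}+\Big\|\FF_T-\sum_{k<K}(Qv_k+N_k[v])\Big\|_{Y^2}\le C_\eta\big(1+\|z\|_{2K}^K\big).
\end{equation}

\emph{Step 4: Bounded energy limits the radiation.} We have $\Box v=g-\FF_T$, and $v$ has compact support in time. So $(E_+-E_-)(g-\FF_T)=0$, and Lemma \ref{l:XY} gives
\begin{equation}\label{radb}
\|(E_+-E_-)\FF_T\|_{X^2}\les1 .
\end{equation}

Fix $j$, write $n=n_j$, and apply $\chi((D_t-n\om_j)/(K\eta))$. By \eqref{eta}, the only monomials of degree less than $K$ that survive have $a_j-b_j=n$ and $a_i=b_i$ for $i\neq j$. Those of degree greater than $n$ contain $n$ factors $z_j$ and at least one more factor. They are therefore bounded in $Y^2$ by $C_\eta\eps\|z_j\|_{2n}^n$.

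The survivors of degree $n$ involve only $z_j$. In their construction, $\GG$ acts near the frequencies $2\om_j,\dots,n\om_j$, where it equals $R_H(D_t)$ by \eqref{eta}. Their image under $E_+-E_-$ is thus an $n$-linear Fourier multiplier applied to $(z_j,\dots,z_j)$. Its $B$-valued symbol does not depend on $\eta$, is smooth near $(\om_j,\dots,\om_j)$, and equals $\Gamma_{j,n}$ at that point.

Subtract $\Gamma_{j,n}$ from the symbol and multiply by $\prod_i\chi((\Om_i-\om_j)/\eta)$. The result has a kernel of norm $O(\eta)$ in $L^1(\R^n;B)$. By the inequalities of Minkowski and H\"older, the image therefore equals $z_j^n\Gamma_{j,n}$, up to an error at most $C\eta\|z_j\|_{2n}^n$ in $L^2_tL^3_x$.

Put $\mathcal Z=\sum_i\|z_i\|_{2n_i}^{n_i}$. Since $K>n_i$, we have $\|z\|_{2K}^K\les\eps\mathcal Z$. Combining \eqref{rem} and \eqref{radb}, we arrive at
\[
\|\Gamma_{j,n_j}\|_{L^3}\|z_j\|_{2n_j}^{n_j}\le C\eta\mathcal Z+C_\eta(1+\eps\mathcal Z).
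\]
Now sum over $j$, and choose first $\eta$ and then $\eps$ small. By Lemma \ref{l:fgr}, $\mathcal Z$ is bounded uniformly in $T$. Hence so is the right side of \eqref{rem}.

\emph{Step 5: Conclusion.} The function $v^b$ is band-limited and bounded in $L^{2K}_tL^3_x$. By Bernstein's inequality and \eqref{rem}, $v$ is bounded in $X^{2K}$. Letting $T\to\infty$, we get $\|w(t)\|_{L^3}\to0$.

Let $\psi(\Om)=\chi((\Om-1)/(K\eta))$. By \eqref{eta}, $\psi(D_t)$ annihilates all monomials of degree less than $K$. So $\psi(D_t)\FF_T$ is bounded in $Y^2$ by \eqref{rem}. As $T\to\infty$, $\FF_T$ converges locally, and boundedly in $Y^\infty$, to a function that differs from $\FF$ only on a bounded time interval. Fatou's lemma gives \eqref{thr}.

Finally, Steps 1--5 used only finitely many conditions on the potential. These are the invertibility of $\TT(0)$ and $\TT(1)$, the simplicity of the $\om_j^2$, the inequalities \eqref{eta}, and $\Gamma_{j,n_j}\ne0$. All of them are open. The eigenfunctions, the symbols, and the kernels $k,k_1$ depend continuously on the potential in the norms used. So the same $\eta$ and $\eps_0$ work for all $V'$ near $V$.
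\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Convergence in the energy space}
\begin{prop}\label{p:scat}
In the setting of Proposition \ref{p:damp}, there is a finite energy free wave $u_L$ with $\|\vec u(t)-(\phi',0)-\vec u_L(t)\|_\HH\to0$ as $t\to\infty$.
\end{prop}
\begin{proof}
Let $w=u-\phi'$. By Proposition \ref{p:damp} and Lemma \ref{l:LtoS},
\[
\eps(t):=\sup_{s\ge t}\|\FF\|_{L^1_tL^2_x([s,s+1])}\to0 .
\]
Moreover, $\FF$ is bounded in $L^1_t(I;L^2\cap W^{1,1})$, uniformly over unit intervals $I$. This follows from \eqref{cauchy} and $\|u^4\nabla u\|_1\le\|u\|_6^2\|u\|_{12}^2\|\nabla u\|_2$.

We must show that
\[
Z(t):=e^{-itD}(w_t+iDw)(t)=Z(0)-\int_0^te^{-isD}\FF(s)\,ds
\]
converges in $L^2$. It is bounded, and by \eqref{disp} it has a weak limit $Z_\infty$. Choose an even $\chi_0\in C_0^\infty(\R)$, equal to $1$ near $[-1,1]$, such that $\psi=1$ near $[1,\infty)\cap\operatorname{supp}\chi_0$.

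\emph{Near the threshold.} Split $\FF=\psi(D_t)\FF+(1-\psi(D_t))\FF$. By \eqref{thr} and Lemma \ref{l:XY}, the contribution of the first term to $\chi_0(D)Z(t)$ converges. For the second term, put
\[
\Phi=\frac{\chi_0(D)(1-\psi(D_t))}{i(D_t-D)}\FF .
\]
The denominator does not vanish on the support of the numerator. So this operator has a bounded, rapidly decaying kernel in time, with values in the bounded operators on $L^2$. Hence $\|\Phi(t)\|_{L^2}\to0$. Since
\[
\partial_s(e^{-isD}\Phi)=e^{-isD}\chi_0(D)(1-\psi(D_t))\FF,
\]
the second contribution converges too.

\emph{Away from the threshold.} Let $\chi_1=(1-\chi_0)^2$. Weak convergence gives
\begin{align*}
\|(1-\chi_0(D))(Z_\infty-Z(t))\|_{L^2}^2&=o(1)-\Re\ang{\chi_1(D)(Z(t)-Z(0)),Z_\infty-Z(t)}\\
&=o(1)-\int_0^t\!\int_t^\infty\ang{\chi_1(D)\cos((s'-s)D)\FF(s),\FF(s')}\,ds'ds .
\end{align*}
Divide both integrals into unit intervals, starting from $t$. By \eqref{W11} and the trivial $L^2$ bound, the double integral is
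\[
\les\sum_{i,j\ge0}\min\big(\ang{i+j}^{-3},\eps(t)\big),
\]
which tends to zero. Thus $Z(t)\to Z_\infty$ in $L^2$. Define the real free wave $u_L$ by $\partial_tu_L+iDu_L=e^{itD}Z_\infty$.
\end{proof}

\subsection{Conclusion}
By Theorem \ref{t:rigid} and Proposition \ref{p:nonres}, the potentials that are both rigid and nonresonant are dense in $\VV$. Let $V$ be one of them. It suffices to find a neighborhood of $V$ on which the conclusion of Theorem \ref{t:main} holds for the given $A$. The union of these neighborhoods is then $\mathcal O_A$.

For $V'$ near $V$, the set $\Sigma_{V'}$ consists of the continuations of the finitely many elements of $\Sigma_V$. Solutions with $\|\vec u(0)\|_\HH\le A$ satisfy a uniform bound $\sup_t\|\vec u(t)\|_\HH\le A'$. Choose $\eps_0$ so that Proposition \ref{p:damp} applies, with the bound $A'$, to every $\phi\in\Sigma_V$. We also take $\eps_0$ less than a quarter of the $L^3$ distance between any two of these steady states.

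By Proposition \ref{p:decay} and rigidity, $\LL_{A'}(V)\subset\Sigma_V$. So by Lemma \ref{l:lim}(2), if $V'$ is close enough to $V$, then $U(0)$ is within $\eps_0/2$ of $\Sigma_V$ in $L^3$ for every $U\in\LL_{A'}(V')$.

Now let $u$ be a solution with potential $V'$ and $\|\vec u(0)\|_\HH\le A$. Applying Lemma \ref{l:lim}(2) to its time translates, we obtain
\[
\limsup_{t\to\infty}\operatorname{dist}_{L^3}(u(t),\Sigma_V)\le\eps_0/2 .
\]
Since $u$ is continuous in $L^3$, it eventually stays near a single $\phi\in\Sigma_V$. We may assume that $\|\phi-\phi'\|_{L^3}\le\eps_0/2$. Then Propositions \ref{p:damp} and \ref{p:scat} give \eqref{res} as $t\to+\infty$. Time reversal gives the other direction. \qed

\section{Carleman estimates}\label{s:carl}

It remains to prove Lemmas \ref{l:carl} and \ref{l:uc}. In both proofs we conjugate by a weight and multiply by the outward derivative.

\begin{proof}[Proof of Lemma \ref{l:carl}]
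Let $\rho=-\log y$, and let a prime denote $\partial_\rho$. Put $h=I_1(ny)$ and $p=-h'/h$. Then
\[
h''=(1+n^2y^2)h,\qquad p\simeq1+ny,\qquad p'=p^2-1-n^2y^2=O(ny).
\]
With $v=f/h$, $\tilde g=g/h$ and $\kappa^2=k^2-n^2\ge0$, the equation becomes
\begin{equation}\label{conj}
v_{tt}-v''+2pv'+\kappa^2y^2v=\tilde g .
\end{equation}
The function $v$ and its derivatives decay exponentially as $\rho\to\pm\infty$, so there are no boundary terms below.

Let $\zeta(t)=\ang{\eps(t-t_0)}^{-2}$, where $\eps$ is a small absolute constant, so that $|\zeta_t|\le\eps\zeta$. Write $\|\cdot\|$ for the norm of $L^2(\zeta\,dt)$. Set
\[
\mathcal A=\int\big(p\|v'\|^2+\kappa^2y^2\|v\|^2\big)d\rho,\qquad\mathcal R=\int\|\tilde g\|^2d\rho .
\]
Multiply \eqref{conj} by $\zeta\bar v'$, integrate, and take real parts. Since $(y^2)'=-2y^2$, we obtain
\begin{equation}\label{c1}
\mathcal A\le\int\big(\|\tilde g\|+\eps\|v_t\|\big)\|v'\|\,d\rho .
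\end{equation}
Multiplying by $\zeta\bar v$ instead gives
\begin{equation}\label{c2}
\int\|v_t\|^2d\rho\le\int\Big(\|v'\|^2+(|p'|+\kappa^2y^2)\|v\|^2+\eps\|v_t\|\|v\|+\|\tilde g\|\|v\|\Big)d\rho .
\end{equation}

We need two more inequalities. First, integration by parts gives $\int y\|v\|^2d\rho\le4\int y\|v'\|^2d\rho$, and hence $\int ny\|v\|^2d\rho\les\mathcal A$. Second, $v$ has spectrum in $\{|\Om|\ge2\}$, so it is the convolution of $v_t$ with a fixed, rapidly decaying kernel. Therefore $\|v\|\les\|v_t\|$, uniformly for $\eps\le1$.

For small $\eps$, \eqref{c2} now gives $\int\|v_t\|^2d\rho\les\mathcal A+\mathcal R$. Then \eqref{c1} gives $\mathcal A\les\mathcal R$. Since $\ang{ky}\les1+ny+\kappa^2y^2$, we have shown that
\[
\int\big(\|v'\|^2+\ang{ky}\|v\|^2\big)d\rho\les\mathcal R .
\]
It follows that
\[
\|v(\rho)\|^2\le\int_\rho^{\rho+1}\big(\|v\|^2+2\|v\|\|v'\|\big)\les\ang{ky}^{-1/2}\mathcal R .
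\]
Apply this to $f$ and to $f_t$, and take the supremum over $t_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:uc}]
The components of $f=\ee\sinh r$ in spherical harmonics of degree $l$ satisfy
\begin{equation}\label{ode}
f_l''=\Big(\nu^2+\frac{l(l+1)}{\sinh^2r}\Big)f_l+(Qf)_l .
\end{equation}
Suppose that $\|f(r)\|_{L^2(\mathbb S^2)}\les e^{-\beta r}$ for some $\beta\ge0$; this holds for $\beta=0$. The homogeneous equation has a basis of solutions asymptotic to $e^{\pm\nu r}$, or to $1$ and $r$ if $\nu=0$. None of its nonzero solutions is $o(e^{-r\Re\nu})$, whereas $f_l$ is, because $\mathfrak a\equiv0$. Variation of constants from infinity therefore gives
\[
|f_l|+|f_l'|\le C_l\,e^{-(\beta+8)r}\qquad(r\ge1).
\]

Fix $r_0>0$ and a cutoff $\vartheta$ that vanishes near $r=0$ and equals $1$ for $r\ge r_0$. Let $v=e^{br}\vartheta f$ with $b=\beta+7$. Conjugate \eqref{ode}, multiply by $\bar v_l'$, integrate, and take real parts. The term $l(l+1)/\sinh^2r$ contributes with a favorable sign, because it is decreasing. Applying the Cauchy--Schwarz inequality and then summing squares over the harmonics, we get
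\begin{equation}\label{c3}
2b\|v'\|\le\|Qv\|+Ce^{br_0}.
\end{equation}
Here the norms are those of $L^2(dr;L^2(\mathbb S^2))$, and $C$ is independent of $b$.

The right side of \eqref{c3} is finite, and $\|v(r)\|_{L^2(\mathbb S^2)}\le\sqrt r\,\|v'\|$. So we may replace $\beta$ by $\beta+6$. By iteration, \eqref{c3} holds for arbitrarily large $b$.

Finally, $\|Qv\|\les\|v'\|$ uniformly in $b$, so this term can be absorbed when $b$ is large. Thus $\|f(r)\|_{L^2(\mathbb S^2)}\les\sqrt r\,e^{b(r_0-r)}$ for $r>r_0$. Letting $b\to\infty$ and then $r_0\to0$ gives $f=0$.
\end{proof}

\end{document}
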